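# Fourier's law from Newton's Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Fourier's law and the nonlinear heat equation from the Hamiltonian dynamics of a three dimensional anharmonic crystal at low temperature, without noise and without a closure assumption. The crystal has nearest neighbour springs and an on-site anharmonicity of fixed, large degree $n$. The initial temperature profile is any smooth positive function, and the conductivity is proportional to $T^{2-n}$. The main step is a proof that the nonlinear, spatially inhomogeneous phonon Boltzmann equation holds for as long as its solution stays smooth.

&nbsp;

A solid whose temperature is not uniform conducts heat, and on the macroscopic scale it does so according to Fourier's law,
$$\mathcal J=-\kappa(T)\nabla T. \tag{1}$$
Its atoms obey Newton's equations. To deduce (1) from these equations is an old problem (see [BLR], [Sp1], [GLM] for reviews). Peierls [Pe] proposed to pass through a Boltzmann equation for the phonons. Bricmont and Kupiainen [BK1] proved (1) for a closure of the equations for the stationary correlation functions, which they expected to become exact in the kinetic limit. In [BK2] they obtained (1), near equilibrium, from the Boltzmann equation. In both works the link with mechanics is an assumption.

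In this paper we prove that link for a family of crystals, and go from Newton's equations to (1). The physical situation is an isolated, unevenly heated, cold sample which is many mean free paths across. Only the initial state is random. We do not treat the quartic potential or the boundary heat baths of [BK1]; we return to these restrictions at the end.

The atoms are indexed by $x\in\Lambda=(\mathbb Z/N\mathbb Z)^3$ and have displacements and momenta $q_x,p_x\in\mathbb R^2=\mathbb C$. The Hamiltonian is
$$H=\sum_{x}\Big(\tfrac12|p_x|^2+\tfrac12|q_x|^2+\tfrac12\sum_{i=1}^3|q_{x+e_i}-q_x|^2+V(q_x)\Big). \tag{2}$$
Here $V\in C_c^\infty(\mathbb R^2)$ is real, invariant under rotation by $2\pi/n$, and equal to $\frac2n\operatorname{Re}q^n$ near the origin. It does not depend on $N$. The dispersion relation is $\omega(k)=(1+2\sum_i(1-\cos k_i))^{1/2}$, and we also write $\omega$ for the Fourier multiplier. Sharing the energy of each spring equally between its ends gives the heat current
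$$j_{x,i}=-\tfrac12\operatorname{Re}\,(\bar p_x+\bar p_{x+e_i})(q_{x+e_i}-q_x).$$

Let $T_{\rm in}$ be a smooth positive function on $\mathbb T^3=(\mathbb R/\mathbb Z)^3$, and let $\vartheta>0$ set the scale of temperatures. We start from the local equilibrium state
$$q_x=\sqrt{\vartheta T_{\rm in}(x/N)}\,(\omega^{-1}\eta)_x,\qquad p_x=\sqrt{\vartheta T_{\rm in}(x/N)}\,\eta'_x, \tag{3}$$
where the $\eta_x,\eta'_x$ are independent standard Gaussian vectors in $\mathbb R^2$. The mean free path is of order $\vartheta^{2-n}$, so $R=N\vartheta^{n-2}$ is the size of the sample in mean free paths.

**Theorem 1.** *There is $n_0$ such that for each $n\ge n_0$ the following holds with $\kappa(T)=\kappa_0T^{2-n}$, where $\kappa_0>0$ is given by (30). Let $T(t,X)$ solve*
$$2\,\partial_tT=\nabla\cdot(\kappa(T)\nabla T),\qquad T(0)=T_{\rm in}, \tag{4}$$
*and let $S<\infty$. There are $C,c,R_0>0$ such that, if $R\ge R_0$, $N\ge N_0(R)$ and $\vartheta=(R/N)^{1/(n-2)}$, then for all $x\in\Lambda$ and $t\in[0,S]$ the state of the crystal at time $RNt$ satisfies*
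$$\Big|\frac{\mathbb E|p_x|^2}{2\vartheta}-T(t,x/N)\Big|\le\frac CR, \tag{5}$$
$$\Big|\frac R\vartheta\,\mathbb E j_x+\big(\kappa(T)\nabla T\big)(t,x/N)\Big|\le\frac CR+Ce^{-cR^2t}. \tag{6}$$

Since $\vartheta R^{-1}\kappa(T)\nabla T=\kappa(\vartheta T)N^{-1}\nabla(\vartheta T)$, (6) is the law (1) in the original units, on every bond. By a diagonal argument we may also let $R\to\infty$ slowly with $N$, and then the errors vanish for $t>0$. The proof gives local equilibrium as well: each local moment of $\vartheta^{-1/2}(q,p)$ is, for large $N$, within $O(1/R)$ of its value in the harmonic Gibbs state at temperature $T(t,x/N)$.

To state the kinetic limit, divide $q$ and $p$ by $\sqrt\vartheta$ and put
$$m=n-1,\qquad \lambda=\vartheta^{(n-2)/2},\qquad\text{so that } R=N\lambda^2.$$
For $\sigma=\pm$ let $u_\sigma=\frac12(\omega^{1/2}q+i\sigma\omega^{-1/2}p)$. Then $u\in\mathcal H=\ell^2(\Lambda\times\{\pm\})$ and $q=au$, where $au=\omega^{-1/2}(u_++u_-)$. Set $\Omega=\sigma\omega$. As long as $\sqrt\vartheta\,\|q\|_\infty$ is small, Newton's equations are
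$$\dot u=-i\Omega u-i\lambda\sigma a^*\bar q^{\,m}. \tag{7}$$

A phonon has a label $\alpha=(k,\sigma)$ and a velocity $v=\nabla_k\Omega$. We write $\int d\alpha=\sum_\sigma\int dk$, with $\int dk=1$. The Boltzmann equation for a real function $W(t,X,\alpha)$ is
$$\partial_tW+v\cdot\nabla_XW=R\,\mathcal C(W), \tag{8}$$
$$\mathcal C(W)(\alpha_1)=2\pi\,m!\int\delta\Big(\sum_{j=1}^nk_j\Big)\delta\Big(\sum_{j=1}^n\Omega_j\Big)\prod_{j=1}^n\frac{W_j}{\omega_j}\ \sum_{j=1}^n\frac{\sigma_1\sigma_j}{W_j}\ d\alpha_2\cdots d\alpha_n, \tag{9}$$
where $W_j=W(\alpha_j)$, and so on. For a $2\times2$ matrix symbol $g(X,k)$ define
$$(\operatorname{Op}g)_{xy}=N^{-3}\sum_{k}g(x/N,k)e^{ik(x-y)},$$
the sum being over the dual of $\Lambda$. Functions of $(X,\alpha)$ are regarded as diagonal symbols. Unless indicated otherwise, $\|\cdot\|$ is the $\ell^2$ norm or the operator norm.

**Theorem 2.** *Let $n\ge n_0$, and let $R,S>0$ be arbitrary. Let $W\in C([0,S];C^{40})$ solve (8). Let $u(0)$ be a centered Gaussian vector, with law invariant under $u\mapsto e^{i\phi}u$, such that $\mathbb E\,u(0)u(0)^*=\operatorname{Op}W(0)+O(1/N)$. Then for some $c>0$, all large $N$ and all $t\in[0,SN]$,*
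$$\|\mathbb E\,u(t)u(t)^*-\operatorname{Op}W(t/N)\|\le N^{-c}.$$
*Moreover, each cumulant of order at least three of linear functionals of $u(t)$ of norm one is $O(N^{-1/16})$.*

The proof of Theorem 2 is an induction in time on two statements: the linearized flow is not too large, and the covariance is close to its predicted value. Together they make the high order correlations very small (Lemmas 1 and 2), which closes the equations (Lemma 3). The closed equations then reproduce both statements with better constants (Lemmas 4 to 6). Theorem 1 follows from the diffusive limit of (8) (Lemmas 7 and 8).

We begin with the harmonic crystal. Write $\langle\theta\rangle=1+|\theta|$. Cuenin and Ikromov [CI, Theorem 1] proved that
$$\sup_{y\in\mathbb Z^3}\Big|\int e^{i(ky-\theta\omega(k))}dk\Big|\le C\langle\theta\rangle^{-7/6}. \tag{10}$$
Since $\omega$ is analytic, the integral is $O(e^{-c|y|})$ for $|y|\ge C|\theta|$. By Parseval's identity its $\ell^1$ norm is therefore at most $C\langle\theta\rangle^{3/2}$. By periodization, this bound and (10) hold on $\Lambda$ for $|\theta|=O(N)$. Both survive the insertion of an amplitude in the Sobolev space $H^2(dk)$, whose Fourier coefficients are summable.

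The precise meaning of (9) is obtained by writing the delta functions as Fourier integrals. For real functions $f_j$ put
$$c_f(y,\theta)=\int\frac f\omega\, e^{iky-i\Omega\theta}d\alpha,\qquad \mathcal M(f_1,\dots,f_m)=\frac{m!}{\omega}\int_0^\infty d\theta\sum_{y}e^{-iky+i\Omega\theta}\prod_{j}\overline{c_{f_j}(y,\theta)}.$$
Then
$$\mathcal C(W)=2\operatorname{Re}\big(d(W)W+e(W)\big),\quad d(W)=m\sigma\mathcal M(\sigma,W,\dots,W),\quad e(W)=\mathcal M(W,\dots,W). \tag{11}$$
We have $\|\langle y\rangle^sc_f\|_{\ell^2}\le C\langle\theta\rangle^s\|f\|_{H^s}$ and $|c_f|\le\|f\|_{L^1}$. Using (10) for the other factors, we get for large $n$
$$\|\mathcal M(f_1,\dots,f_m)\|_{H^s}\le C\|f_1\|_{H^s}\|f_2\|_{L^1}\prod_{j\ge3}\|f_j\|_{H^2},\qquad 0\le s\le50. \tag{12}$$
In particular, in Theorem 2 the symbols $W$, $d(W)$ and $e(W)$ are Lipschitz in time with values in $C^{20}$.

For $C^{20}$ symbols, $\operatorname{Op}g$ is bounded, and $\operatorname{Op}$ respects products and adjoints up to $O(1/N)$. With $U_t=e^{-it\Omega}$, diagonal $g$ and $|t|=O(N)$,
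$$U_{-t}(\operatorname{Op}g)U_t=\operatorname{Op}\big(g(X+tv/N,\alpha)\big)+O(1/N). \tag{13}$$
These facts follow by expanding $g$ in a Fourier series, because commuting $e^{2\pi ijx/N}$ through a multiplier shifts $k$ by $2\pi j/N$. If $g$ is off-diagonal, the left side of (13) equals the time derivative of $U_{-t}\operatorname{Op}((2i\Omega)^{-1}g)U_t$ up to $O(1/N)$. Its integral over a time interval of length $O(N)$ is then $O(1)$.

We now set up the induction. Let $z(t)=U_{-t}u(t)$ and $a_t=aU_t$, so that $q(t)=a_tz(t)$. Let $\Phi(t)=\partial z(t)/\partial z(0)$, a real-linear operator on $\mathcal H$. Equation (7) becomes
$$\dot z=\lambda F_t(z),\quad \dot\Phi=\lambda A_t(z)\Phi,\qquad F_t(z)=-i\sigma a_t^*(\overline{a_tz})^m,\quad A_t=DF_t. \tag{14}$$
Since $\Phi$ is symplectic, $\Phi^{-1}=-(i\sigma)\Phi^*(i\sigma)$. Thus $\Phi^{-1}$ and its increments have the same norms as $\Phi$ and its increments.

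Let $\Gamma(t,s)=\mathbb E\,z(t)z(s)^*$. For $s\le t$ its predicted value is
$$\Gamma_W(t,s)=\operatorname{Op}\Big(W\big(\tfrac sN,X+\tfrac sNv,\alpha\big)\exp\Big[R\int_{s/N}^{t/N}d(W)(r,X+rv,\alpha)\,dr\Big]\Big).$$
Write $z(0)=(\Gamma(0,0)/2)^{1/2}\xi$, with $\xi$ a standard Gaussian vector in the real Hilbert space $\mathcal H$. Until Theorem 2 is proved, $\nabla$ is the gradient in $\xi$. The law of the trajectory is invariant under $z\mapsto e^{2\pi i/n}z$. Hence *a product of $j$ complex-linear and $j'$ antilinear functionals of $z$ has mean zero unless $n$ divides $j-j'$.*

We use the parameters
$$K=N^\varepsilon,\qquad \tau=\lfloor N^{10^{-5}}\rfloor,\qquad w=\tau^{100},\qquad K_1=N^{1/200},\qquad \zeta=N^{-1/16}.$$
Constants $C$ never depend on $N$. We write $A\lesssim B$ for $A\le CK^{C'}B$, where $C'$ depends only on $n$. We choose $\varepsilon\le1/100$ after $n$, so small that all these factors $K^{C'}$ are below $\tau^{1/10}$. A quantity is *negligible* if it is $O(N^{-2000})$.

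Given $t_*\le SN$, let $\mathcal G_\beta$ be the set of $\xi$ such that for all $s,t\in[0,t_*]$
$$\|\Phi(t)\|\le \beta K,\qquad \|\Phi(t)-\Phi(s)\|\le \beta K_1\big(|t-s|/N\big)^{1/4},\qquad \|u(t)\|_\infty\le \beta K^3. \tag{15}$$
On $\mathcal G_2$ we have $\sqrt\vartheta\,\|q\|_\infty\to0$, so (14) holds there. The induction hypothesis is
$$\mathbb P(\mathcal G_1)\ge\tfrac12,\qquad \|\Gamma(t,s)-\Gamma_W(t,s)\|\le\tau^{-4}\quad(0\le s\le t\le t_*). \tag{16}$$
We assume (16) in Lemmas 1 to 6, and all times there belong to $[0,t_*]$. By (10) and (13) it implies $\|\Gamma(t,s)\|\le C$ and
$$\big|\mathbb E\,(a_{t'}z(t))_x\overline{(a_{s'}z(s))_y}\big|\le C\big(\langle t'-s'\rangle^{-1}+\tau^{-4}\big). \tag{17}$$

The higher derivatives of the flow are built from the *vertex*
$$\mathcal V(g_1,\dots,g_l)(t)=\lambda\Phi(t)\int_0^t\Phi(s)^{-1}D^lF_s(z(s))[g_1(s),\dots,g_l(s)]\,ds,\qquad 2\le l\le m.$$
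Indeed, differentiating (14) shows that for $j\ge2$ the derivative of $z(t)$ with respect to $z(0)$ in the directions $h_1,\dots,h_j$ is a finite sum of nested vertices, with the paths $\Phi(\cdot)h_i$ as innermost arguments. A vertex depends on $g_i$ only through the field $a_sg_i(s)$. For a path $g$ put
$$|g|=\sup_t\|g(t)\|+K_1^{-1}\sup_{s\ne t}\|g(t)-g(s)\|\,(N/|t-s|)^{1/4}.$$

**Lemma 1.** *On $\mathcal G_2$,*
$$|\mathcal V(g_1,\dots,g_l)|\lesssim N^{-1/15}\,|g_1|\,|g_2|\prod_{i\ge3}\sup_s\|a_sg_i(s)\|_\infty. \tag{18}$$
*This remains true on $[0,b]$ for any $b\le t_*$, and with arbitrary bounded fields in place of $a_sg_i(s)$, $i\ge3$. Moreover, $\mathcal G_2$ contains the $K$-neighbourhood of $\mathcal G_1$.*

**Proof.** By (10) and interpolation, $a_ta_s^*$ maps $\ell^{3/2}$ to $\ell^3$ with norm at most $C|t-s|^{-7/18}$. Young's inequality in time and the $TT^*$ argument give, for an interval $I$,
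$$\|a_th\|_{L^3(I;\ell^3)}\le C|I|^{5/36}\|h\|. \tag{19}$$
Approximate a path $g$ by step functions on the dyadic subintervals of $I$. The difference between two successive approximations has $2^j$ steps, each of size at most $CK_1|g|2^{-j/4}$. By (19) it contributes at most $CK_1|g|\,|I|^{5/36}2^{j(1/3-1/4-5/36)}$, which is summable in $j$. So (19) holds for $a_tg(t)$, with $K_1|g|$ in place of $\|h\|$.

Now test the integral in $\mathcal V$, restricted to $I$, against a unit vector $h$. The path $(\Phi(s)^{-1})^*h$ has norm $\lesssim1$. Hölder's inequality for this path, $g_1$ and $g_2$ gives the bound
$$\lesssim\lambda K_1^3|I|^{5/12}|g_1||g_2|\prod_{i\ge3}\sup_s\|a_sg_i\|_\infty.$$
Since $5/12>1/4$ and $\lambda K_1^3N^{5/12}\le CN^{-1/15}$, (18) follows.

Finally, move $\xi$ along a segment of length $K$ starting in $\mathcal G_1$. While the segment stays in $\mathcal G_2$, (18) with $l=2$ shows that each path $\Phi(\cdot)h$, $\|h\|=1$, changes by $\lesssim N^{-1/15}$ in the norm $|\cdot|$. Also $\|u(t)\|_\infty$ changes by at most $CK^2$. So the segment stays in $\mathcal G_{3/2}$, and by continuity it never leaves $\mathcal G_2$. ∎

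By Gaussian concentration [Le], $\xi$ is at distance more than $K-2$ from $\mathcal G_1$ with probability at most $e^{-K^2/3}$. Let $\chi$ be a smooth cutoff, equal to $1$ at distance at most $K-2$ from $\mathcal G_1$ and to $0$ at distance at least $K$. By mollifying and averaging we may take it invariant under $\xi\mapsto e^{2\pi i/n}\xi$, with each derivative bounded by a power of $N$.

*From now on every random variable is multiplied by $\chi$.* On the support of $\chi$ all our variables and their derivatives are polynomially bounded in $N$. Hence terms containing $1-\chi$ or a derivative of $\chi$ are smaller than any power of $1/N$, and we omit them. Energy conservation bounds the moments of $\|z(t)\|$ by powers of $N$, so the cutoff changes the moments of $z$ by equally small amounts.

We need two more facts on Gaussian measures. The first is the Poincaré inequality,
$$\|G-\mathbb EG\|_{L^P}\le C_P\|\nabla G\|_{L^P},\qquad P<\infty. \tag{20}$$
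The second is the tree formula for cumulants [BrK], [AR]:
$$\operatorname{cum}(G_0,\dots,G_j)=\sum_{\mathcal T}\int_{[0,1]^{\mathcal T}}d\rho\ \mathbb E\prod_{\{i,i'\}\in\mathcal T}(\nabla_{\xi^i}\cdot\nabla_{\xi^{i'}})\prod_iG_i(\xi^i). \tag{21}$$
The sum is over the trees with nodes $0,\dots,j$, with one parameter $\rho_e$ for each edge. The $\xi^i$ are jointly Gaussian copies of $\xi$. The covariance of $\xi^i$ and $\xi^{i'}$ is the identity times the smallest $\rho_e$ on the path from $i$ to $i'$.

A *linear observable at time $s$* is a real-linear, complex-valued functional of $z(s)$ of norm $O(1)$. For two such observables, (18) and (20) give
$$\big\|\nabla G(\xi^i)\cdot\nabla G'(\xi^{i'})-\mathbb E\,\nabla G(\xi^i)\cdot\nabla G'(\xi^{i'})\big\|_{L^P}\lesssim N^{-1/15}. \tag{22}$$
Fix $p=\lceil10/\varepsilon\rceil$, so that $p\ge1000$ and $K^{2p}\le N^{21}$.

**Lemma 2.** (a) *A cumulant of three or more linear observables is $O(\zeta)$.*

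(b) *Let $j\ge2$, and let each of $G_1,\dots,G_j$ be of the form $(a_tz(b))_x$ or its conjugate, with the same $b$ and with $t\ge b+\tau$. If $G_0$ is a linear observable at a time $s\le b$, then*
$$|\operatorname{cum}(G_0,\dots,G_j)|\le C\tau^{-j}.$$
*If $G_0$ is a multilinear form of norm at most $N^4$ in at most $2p$ operators $\Phi(s)$, $s\le b$, the bound is $CN^{25}\tau^{-j}$.*

**Proof.** Use (21) and expand all derivatives into vertices. Consider one term, and let $\nu$ be its number of vertices. A contraction of multilinear forms along a tree is bounded by a constant times the product of their norms, as one sees by removing the leaves one at a time. By (18) each vertex gives a factor $\zeta$. This also absorbs the powers of $K$ carried by its at most $n$ lines. Each node of $\mathcal T$ that is not a leaf contains a vertex. In case (a) there is such a node, which proves (a).

In case (b), at least $j-\nu$ of the nodes $1,\dots,j$ are leaves. A leaf $i$, attached to the node $i'$, enters one vertex, through the field
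$$\varphi_i(y,s)=\nabla q_y(s)(\xi^{i'})\cdot\nabla G_i(\xi^i),\qquad s\le b,$$
taken for each real component of $q$. At every vertex choose two arguments to play the role of $g_1,g_2$ in (18). At least $j-3\nu$ leaves among $1,\dots,j$ are not chosen. For each of them, split $\varphi_i$ into its mean and its fluctuation, and expand.

The supremum of the fluctuation over $y$ and $s$ is $O(\zeta)$ in every $L^P$. To see this, apply (22) to $\varphi_i$ and to $\partial_s\varphi_i$, which has the same form because $\dot q_y$ is again a linear observable. Then take $P$ large, and use a sum over $y$ and Sobolev's inequality in $s$.

The mean of $\varphi_i$ depends only on the parameter $\rho_e$ of the edge $e=\{i,i'\}$. Once $\varphi_i$ has been replaced by its mean, nothing depends on $\xi^i$. The joint law of the other copies does not depend on $\rho_e$, because $i$ is a leaf. We may therefore integrate the mean over $\rho_e$. By (21) for two variables, the result is the covariance of $q_y(s)$ and $G_i$. This is $O(1/\tau)$ by (17).

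Thus the term is at most $C\zeta^\nu\tau^{-\max(j-3\nu,0)}\le C\tau^{-j}$. If $G_0$ is a form in $\Phi$, there is an additional factor $CN^4K^{2p}$. ∎

We can now close the equations. Put $Z=(z,\Phi)$, and let $\mathcal L_t$ be the derivative along the vector field $(F_t(z),A_t(z)\Phi)$. For unit vectors $f,h$ and a fixed earlier time $s$, consider the following functions of $Z$:
$$\phi_1=(f,z)\overline{(h,z(s))},\qquad \phi_2=(f,z)\overline{(h,z)},$$
$$\phi_3=\operatorname{tr}(\Phi\Phi^*)^p,\qquad \phi_4=\operatorname{tr}\big[(\Phi-\Phi(s))(\Phi-\Phi(s))^*\big]^{1000}.$$
The scalar product is linear in its second argument, the traces are real traces, and $\mathcal L_t$ does not act on $z(s)$ or $\Phi(s)$.

**Lemma 3.** *For each of these functions and $s\le b\le t-\tau$, up to a negligible error,*
$$\frac d{dt}\mathbb E\,\phi(Z(t))=\lambda^2\int_b^t\mathbb E\,(\mathcal L_r\mathcal L_t\phi)(Z(r))\,dr. \tag{23}$$

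**Proof.** By (14) the two sides differ by $\lambda\mathbb E(\mathcal L_t\phi)(Z(b))$. This is a sum of $O(N^3)$ terms $\lambda\mathbb E\,G^jG_0$. Here $G$ is $(a_tz(b))_x$ or its conjugate, $j$ is $n-1$ or $n-2$, and $G_0$ is as in Lemma 2(b). By symmetry $\mathbb EG^i=0$ for $1\le i\le j$. Hence $\mathbb E\,G^jG_0=\operatorname{cum}(G_0,G,\dots,G)$. The sum is $O(N^{28}\tau^{2-n})$, which is negligible for $n\ge n_0$. ∎

We shall integrate (23) over *windows* $I=[t_1,t_1+w]\subset[2\tau,t_*]$, and freeze $Z$ at the time $t_0=t_1-2\tau$. For any times $r,t,t_0$ within $3w$ of each other, (14), (15) and the $\ell^1$ bound on the free kernel give
$$\|a_t(z(r)-z(t_0))\|_\infty\lesssim\lambda w^3,\qquad \|\Phi(r)\Phi(t_0)^{-1}-1\|\lesssim\lambda|r-t_0|,\qquad \|a_tz(r)\|_\infty\le CK^3. \tag{24}$$
Within a window we write $z=z(t_0)$ and $q_t=a_tz$, and we evaluate $F_t$ and $A_t$ at this $z$. We also put
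$$B_{t,r}=D(A_tF_r)=A_tA_r+D^2F_t[F_r,\cdot\,].$$

For a lag $\theta\ge0$ and a displacement $y$, call *elementary* an operator of the form
$$\mathcal O_t=P_t^*\,O_t\,P_t'. \tag{25}$$
Here each of $P_t,P_t'$ is $a_t$ or $a_{t-\theta}$, possibly composed with $i\sigma$ on the right, and with a fixed translation, phase or complex conjugation on the left. The operator $O_t$ is multiplication by
$$O_{t,x}=\bar q_{t,x}^{\,i}\,q_{t-\theta,x-y}^{\,j},\qquad i,j\ge n-3,\quad i+j=2n-4.$$
Let $r=t-\theta$, and write the convolutions $a_ta_r^*$ and $a_t\sigma a_r^*$ as sums of translations. This shows that $A_tA_r$, $A_t^*A_r$, $A_tA_r^*$ and $D^2F_t[F_r,\cdot\,]$ are combinations of elementary operators. The coefficients do not depend on $t$, and their absolute values sum to at most $C\langle\theta\rangle^{3/2}$.

**Lemma 4.** *For $s\le t\le t_*$ we have $\|\Gamma(t,s)-\Gamma_W(t,s)\|\le C\tau^{-5}$.*

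**Proof.** By (20) and (24), $\Gamma$ changes by $\lesssim\lambda w$ when one of its arguments moves by at most $3w$. The same is true of $\Gamma_W$. So it suffices to compare their increments over windows.

Use (23) for $\phi_1$ and $\phi_2$, with $b=t-\tau$ and $s\le t_0$. The integrand consists of matrix elements of
$$\mathbb E\,F_tF_r^*,\qquad \mathbb E\,(A_tF_r)\,z(s)^*,\qquad \mathbb E\,(A_tF_r)\,z^*$$
and their adjoints. These are covariances of centered variables. By (20) and (24), freezing $z(r)$ at $t_0$ changes them by $\lesssim\lambda w^4$. Put
$$\mathsf C=a_t\Gamma(t_0,t_0)a_r^*,\qquad \mathsf G=a_t\sigma a_r^*.$$
The rows and columns of these matrices are bounded in $\ell^2$.

The first term is $\sigma a_t^*\mathsf Ma_r\sigma$, with $\mathsf M_{xy}=\mathbb E\,\bar q_{t,x}^{\,m}q_{r,y}^m$. Expand $\mathsf M_{xy}$ in cumulants. The pairings give $m!\,\overline{\mathsf C}_{xy}^{\,m}$. Any other partition with at least two pairs gives $O(\zeta|\mathsf C_{xy}|^2)$, by Lemma 2(a). A partition with at most one pair gives $O(\tau^{-m})$, by Lemma 2(b), since $t,r\ge t_0+\tau$. By Schur's test, $\mathsf M$ differs from its Gaussian value by $O(\zeta)$ in operator norm.

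For the other two terms, let $G$ be a real linear observable. By (21) for two variables,
$$\mathbb E\,(f,A_tF_r)\,G=\int_0^1d\rho\ \mathbb E\,(f,B_{t,r}Y),$$
where $Y$ is the derivative of $z(\xi^0)$ in the direction $\nabla G(\xi^1)$. The vector $Y$ does not depend on $t$ or $r$. It satisfies $\|Y\|\lesssim1$ and $\int d\rho\,\mathbb EY=\mathbb E\,zG$.

We claim that $B_{t,r}$ may be replaced by its mean after averaging over the window. For an elementary operator,
$$\mathbb E\Big\|\frac1w\int_I(\mathcal O_t-\mathbb E\mathcal O_t)^*f\,dt\Big\|^2\le\frac C{w^2}\iint_{I^2}\sum_{x,x'}|(P_tf)_x|\,|(P_{t'}f)_{x'}|\,|(P'_tP'^*_{t'})_{xx'}|\,|\operatorname{Cov}(O_{t,x},O_{t',x'})|,$$
where the covariance is that of the real components. By Lemma 2(a) it equals its Gaussian value up to $O(\zeta)$. Since $O$ has even degree, each Gaussian term contains at least two covariances joining the two monomials. The Gaussian value is thus summable in $x$ and in $x'$, uniformly. By (10) and Schur's test, the right side is at most $C(w^{-1}+\zeta w^{3/2})\le C/w$. Summing over $y$ and integrating over $\theta\le\tau$, we see that the replacement costs $\lesssim\tau^{5/2}w^{-1/2}$.

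By symmetry $\mathbb E\,D^2F_t[F_r,\cdot\,]=0$. Also $A_tA_r=m^2\sigma a_t^*\mathsf M'a_r$, with $\mathsf M'_{xy}=\bar q_{t,x}^{\,m-1}\overline{\mathsf G}_{xy}q_{r,y}^{m-1}$. By Lemma 2(a), its mean is the Gaussian one up to $O(\zeta\tau^{3/2})$. Define
$$\mathcal D_t=m\,m!\int_{t-\tau}^t\sigma a_t^*\big(\overline{\mathsf G}_{xy}\overline{\mathsf C}_{xy}^{\,m-1}\big)a_r\,dr,\qquad \mathcal E_t=m!\int_{t-\tau}^t\sigma a_t^*\big(\overline{\mathsf C}_{xy}^{\,m}\big)a_r\sigma\,dr,$$
where the parentheses denote the matrices with these entries. We have shown that, up to $O(\lambda^2w\tau^{-5})$,
$$\begin{aligned}\Gamma(t_1+w,t_1+w)-\Gamma(t_1,t_1)&=\lambda^2\int_I\big(\mathcal D_t\Gamma(t_0,t_0)+\mathcal E_t+\text{adjoint}\big)dt,\\ \Gamma(t_1+w,s)-\Gamma(t_1,s)&=\lambda^2\int_I\mathcal D_t\,dt\ \Gamma(t_0,s).\end{aligned}\tag{26}$$

These closure equations are stable, uniformly in $N$. By (17), $|\mathsf C_{xy}|\le C\langle t-r\rangle^{-1}$, and the same holds with $\Gamma_W$ in place of $\Gamma$. In each integrand bound all factors but two in this way, and apply Schur's test to the remaining two. This gives $\|\mathcal D_t\|\le C$. It also shows that replacing $\Gamma$ by $\Gamma_W$ changes $\mathcal D_t$ and $\mathcal E_t$ by at most $C\|(\Gamma-\Gamma_W)(t_0,t_0)\|$.

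After this replacement, (13) gives
$$\mathsf C_{xy}=c_{W(t/N,x/N,\cdot)}(x-y,t-r)+O(w/N),\qquad \mathsf G_{xy}=c_\sigma(x-y,t-r)+O(1/N).$$
Hence $U_t\mathcal D_tU_{-t}$ and $U_t\mathcal E_tU_{-t}$ are, up to $O(\tau^{-5})$, operators with $C^{20}$ symbols whose diagonal parts are $d(W)$ and $e(W)$. The error includes the lags $\theta>\tau$, estimated as in (12). The off-diagonal parts contribute $O(1/w)$ to the average over $I$, by the remark after (13). Equations (8), (11) and (13) now show that $\Gamma_W$ satisfies (26), with an error of the same size.

Since $\lambda^2t_*\le RS$, Gronwall's inequality applied to the first line of (26) proves the lemma for $s=t$. Applied next to the second line, it proves the lemma for all $s\le t$. ∎

It remains to improve the bounds on $\Phi$. We need a growth rate of $o(\log N)$ per unit of kinetic time, so no power of $K$ may be lost in the main term of the next estimate.

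**Lemma 5.** *Let $\mathcal O_t$ be elementary with $\theta\le\tau^4$, and let $E\subset I\cap(I+\theta)$ be measurable. Then*
$$\Big\|\frac1w\int_E\mathcal O_t\,dt\Big\|\le C\langle\theta\rangle^{-3}\sqrt{\log N}+\Xi,\qquad \|\Xi\|_{L^P}\le C_Pw^{-1/6}\quad\text{for all }P<\infty.$$

**Proof.** Let $z'$ be the centered Gaussian vector with the same covariance as $z$. We first compare $z$ with $z'$.

For this step allow $O_{t,x}$ in (25) to be any polynomial of degree at most $2n$, with bounded coefficients, in the real components of $q_{t,x}$ and $q_{t-\theta,x-y}$. Suppose that $E$ lies in an interval of length $\ell\ge\max(\theta,\log^2N)$. Partition $\Lambda$ into boxes $Q$ with sides between $\ell$ and $2\ell$, and put
$$\mathcal N_Q(z)=\Big\|\frac1\ell\int_EP_t^*\,1_QO_t\,P_t'\,dt\Big\|.$$
These functions have two properties.

First, up to $O(e^{-c\ell})$, the field $1_QP_tf$ depends only on the values of $U_{\inf E}f$ in a box of side $C\ell$, and similarly for $P_t'$. These larger boxes have bounded overlap. So the same norm without $1_Q$ is at most $C\max_Q\mathcal N_Q$, plus a negligible multiple of $\sup|O|$.

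Second, cut off $O$ smoothly where one of its arguments exceeds a level $h\ge1$. By Hölder's inequality and (19), $\mathcal N_Q$ is then Lipschitz in $z$, with constant $Ch^{\deg O}\ell^{-7/12}$.

Take $\ell=w$ and $h=K^4$. The cutoff has no effect for $z$, by (24), and a negligible effect for $z'$. Up to exponentially small errors, $\mathcal N_Q$ is a $1$-Lipschitz function $\psi$ of a vector $Y$ of $O(w^3)$ real linear observables. Let $Y'$ be an independent Gaussian vector with the same covariance. For smooth $\psi$, (21) and Gaussian integration by parts give
$$\frac d{dr}\mathbb E\,\psi(\sqrt r\,Y+\sqrt{1-r}\,Y')=\frac12\sum_{i,j}\int_0^1d\rho\ \mathbb E\,\partial_{ij}\psi\cdot\big(\nabla Y_j(\xi^0)\cdot\nabla Y_i(\xi^1)-\mathbb EY_iY_j\big).$$
By (22) this is at most $Cw^6\zeta\sup|\partial^2\psi|$. Mollifying $\psi$ on the scale $\zeta^{1/2}$ therefore gives
$$|\mathbb E\mathcal N_Q(z)-\mathbb E\mathcal N_Q(z')|\le Cw^6\zeta^{1/2}\le1/w.$$
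By (20), the fluctuation of $\mathcal N_Q(z)$ is $\lesssim w^{-7/12}$ in every $L^P$. Taking $P$ large to control the maximum over $Q$, we obtain
$$\Big\|\frac1w\int_EP_t^*O_tP_t'\,dt\Big\|\le C\max_Q\mathbb E\mathcal N_Q(z')+\Xi',\qquad \|\Xi'\|_{L^P}\le C_Pw^{-1/2}. \tag{27}$$

Now return to the monomial in (25), and expand it in Wick monomials with respect to $z'$. Write $O=O^>+O^<$, where $O^>$ collects the Wick monomials of degree at least $M=4000$.

For $O^>$, let $\mathsf T$ be the operator whose norm is $\mathcal N_Q(z')$. Then $\mathbb E\operatorname{tr}(\mathsf T^*\mathsf T)^{20}$ is an average over $40$ times. Suppose that one of these is at distance more than $2\sqrt w$ from all the others. In Wick's theorem, its $M$ or more fields must all be paired with distant fields, and each such pair gives $O(\tau^{-4})$ by (17). The trace has $O(w^{120})$ terms, so this case contributes
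$$O(w^{120}\tau^{-4M})=O(w^{-40}).$$
Otherwise the times form at most $20$ clusters. Such configurations have relative measure $O(w^{-10})$. For them we bound the trace by the rank times the product of the norms, which has mean $O(w^3\log^Cw)$. Since $7/40>1/6$, we get $\mathbb E\mathcal N_Q(z')\le Cw^{-1/6}$. By (27), $O^>$ contributes only to $\Xi$.

Each term of $O^<$ contains at least three contractions, so its coefficient is $O(\langle\theta\rangle^{-3})$ by (17). With $\mu(q)=1+|q|^M$ we thus have
$$|O^<_{t,x}|\le C\langle\theta\rangle^{-3}\big(\mu(q_{t,x})+\mu(q_{t-\theta,x-y})\big).$$
A space-time translate of a free wave $a_tf$ is again a free wave. By the Cauchy–Schwarz inequality, $O^<$ therefore contributes at most $C\langle\theta\rangle^{-3}\Theta(z)$, where
$$\Theta(z)=\Big\|\frac1w\int_Ia_t^*\mu(q_t)a_t\,dt\Big\|.$$
By (27) and the positivity of $\mu$, it suffices to prove $\mathbb E\Theta(z')\le C\sqrt{\log N}$.

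To do so, cut $I$ into intervals of length $\ell=(\log N)^{10M}$, and take $O=\mu$ and $h=\log N$. The Gaussian field exceeds $h$ somewhere with probability at most $N^Ce^{-c\log^2N}$, so the cutoff is harmless. Each $\mathcal N_Q(z')$ is at most a constant times the supremum of $\mu$ over a space-time box of side $2\ell$. Its mean is therefore at most $C(\log\ell)^M$. Its Lipschitz constant is below $(\log N)^{-2}$. By Gaussian concentration it exceeds its mean by more than $r$ with probability at most $e^{-cr^2\log^4N}$. Taking the maximum over all boxes and intervals gives $\mathbb E\Theta(z')\le C(\log\log N)^M$. ∎

**Lemma 6.** *For large $N$, $\mathbb P(\mathcal G_\beta)\ge\frac12$ with $\beta=K^{-1/4}$.*

**Proof.** We check the three bounds in (15). By (14) it suffices to do so at integer times, with room to spare.

For the first, take $\phi=\phi_3$ and put $\Sigma=\Phi\Phi^*$. We have
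$$\mathcal L_r\mathcal L_t\phi=D^2\phi[A_t\Phi,A_r\Phi]+D\phi[B_{t,r}\Phi].$$
For any operator $X$,
$$D\phi[X\Phi]=2p\operatorname{tr}\Sigma^pX,\qquad |D^2\phi[X\Phi,X\Phi]|\le C\operatorname{tr}\Sigma^p(XX^*+X^*X). \tag{28}$$
Indeed, the second derivative is a sum of traces $\operatorname{tr}\Sigma^iX'\Sigma^{p-i}X''$, with $X',X''\in\{X,X^*\}$. One diagonalizes $\Sigma$ and uses $x^iy^{p-i}\le x^p+y^p$ for its eigenvalues.

Cut the window into blocks $J$ of length $\tau^4$. For $t\in J$ use (23) with $b=\min(\inf J,t-\tau)$, and integrate over $I$. By (24) and Hölder's inequality for traces, freezing $Z$ at $t_0$ costs $o(\lambda^2w)\mathbb E\phi$. The region $r<\inf J$ has total area at most $w\tau^{-2}$, and there the integrand is $\lesssim\tau^{3/2}\phi$. So this region also costs $o(\lambda^2w)\mathbb E\phi$.

There remain the triangles $r<t$, with $r,t\in J$. Put $X_J=\int_JA_t\,dt$. On a triangle the term with $D^2\phi$ integrates to $\frac12D^2\phi[X_J\Phi,X_J\Phi]$. By (28), the triangles contribute at most $C\lambda^2\,\mathbb E\,(\|Y_1\|+\|Y_2\|)\phi$, where
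$$Y_1=\sum_J(X_JX_J^*+X_J^*X_J),\qquad Y_2=\sum_J\iint_{r<t,\ r,t\in J}B_{t,r}\,dr\,dt.$$
Write $Y_1$ and $Y_2$ as integrals over the lag $\theta\le\tau^4$, and apply Lemma 5. The function $\langle\theta\rangle^{3/2-3}$ is integrable, and $(\tau^4)^{5/2}w^{-1/6}\le\tau^{-6}$. By Markov's inequality with $P$ large, $\|Y_1\|+\|Y_2\|\le Cw\sqrt{\log N}$ outside an event of negligible probability.

Since $1\le\phi\le N^{25}$ on the support of $\chi$, the mean $\mathbb E\phi$ grows by at most a factor $1+C\lambda^2w\sqrt{\log N}$ per window. The time intervals left over at the two ends cost a bounded factor, by (24). Hence
$$\mathbb E\,\phi\le CN^3e^{C\sqrt{\log N}}\le N^4.$$
It follows that $\|\Phi(t)\|>K^{1/2}$ has probability at most $CN^4K^{-p}\le CN^{-6}$.

For the second bound take $\phi=\phi_4$ and $b=t-\tau$. Here a crude estimate is enough:
$$|\mathcal L_r\mathcal L_t\phi|\lesssim\tau^{3/2}\operatorname{tr}|\Phi-\Phi(s)|^{1998}.$$
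Let $y=N^{-3}\sup_{s\le r\le t}\mathbb E\phi(Z(r))$. We use (24) on $[s,s+\tau]$ and (23) afterwards, and find
$$y\le C(\tau^3/N)^{1000}+C\lambda^2\tau^3(t-s)\,y^{999/1000}.$$
Thus $y\le C(\tau^3(t-s)/N)^{1000}$ for $t-s\ge1$. By Markov's inequality,
$$\mathbb P\Big(\|\Phi(t)-\Phi(s)\|>N^{1/300}\big((t-s)/N\big)^{1/2}\Big)\le CN^{3-20/3}\tau^{3000}\le N^{-3}.$$
There are only $O(N^2)$ pairs of integer times.

For the third bound, $u_x(t)$ is centered, so (20) gives $\|u_x(t)\|_{L^P}\le C_PK$. Taking $P$ large, we get $\sup_t\|u(t)\|_\infty\le K^2$ with probability tending to one. ∎

**Proof of Theorem 2.** The hypothesis (16) holds at $t_*=0$. Suppose it holds at $t_*$. In one more unit of time, $\|u\|_\infty$ grows by at most a constant factor, because the force is globally Lipschitz. On $\mathcal G_\beta$ we then have $\|\dot\Phi\|\lesssim\lambda$ during this time. So Lemma 6 gives the first half of (16) at $\min(t_*+1,SN)$.

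Lemma 1, the cutoff and (24) use only this half. By (20), $\Gamma$ then changes by $\lesssim\lambda$ during the step, and Lemma 4 gives the second half. No constant depends on $t_*$, so (16) holds at $t_*=SN$ for large $N$. The theorem follows from (13) and Lemma 2(a). ∎

We turn to the diffusive limit of (8). From here on $\nabla=\nabla_X$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\omega^2d\alpha)$. Let $L=-D\mathcal C(1/\omega)$. By homogeneity, $D\mathcal C(T/\omega)=-T^{n-2}L$.

**Lemma 7.** *For $n\ge n_0$ we have $\mathcal C(T/\omega)=0$ and $(1/\omega,\mathcal C(W))=0$. The operator $L$ is self-adjoint and nonnegative, and its kernel is spanned by $1/\omega$. On the orthogonal complement of the kernel, $e^{-tL}$ decays exponentially in $L^2$ and in $H^{50}$.*

**Proof.** Replace $\delta(\sum\Omega_j)$ in (9) by a narrow Gaussian. The Fourier integrals converge absolutely, so the limit is (11), and a factor $\sum\Omega_j$ in the integrand gives zero in the limit. This proves the first identity, and, after symmetrization, the second. It also shows that $L$ is symmetric, with
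$$(f,Lf)=\frac{2\pi\,m!}n\int\delta\Big(\sum k_j\Big)\delta\Big(\sum\Omega_j\Big)\Big(\sum_jh(\alpha_j)\Big)^2\prod_j\frac{d\alpha_j}{\omega_j^2},\qquad h=\sigma\omega^2f. \tag{29}$$

Consider the image of the measure $\omega^{-2}d\alpha$, normalized, under $\alpha\mapsto(k,\Omega)$. Under this law $\Omega$ has mean zero. The characteristic function has modulus less than one away from the origin and vanishes at infinity. By (10), its tenth power is integrable. Fourier inversion then gives the local limit theorem: $\sqrt j$ times the density of the $j$-th convolution power converges to a positive constant, uniformly on compact sets. For large $n$ this has two consequences. First,
$$\nu:=-2\operatorname{Re}d(1/\omega)=2\omega\operatorname{Re}e(1/\omega)\ge c>0.$$
Second, any eight phonons can be completed to a *resonant* $n$-tuple, that is, one with $\sum k_j=0$ and $\sum\Omega_j=0$.

We have $L=\nu-\mathcal K$, where $\mathcal K$ maps $L^2$ to $H^{50}$ by (12). So $\mathcal K$ is compact, and the elements of $\ker L$ lie in $H^{50}$.

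Let $Lf=0$. Near a resonant $n$-tuple whose velocities are not all equal, the resonant set is a manifold, and the measure in (29) has a positive density on it. Hence $\sum h(\alpha_j)=0$ there. Lagrange multipliers give $\nabla_kh(\alpha_j)=\gamma+\beta v(\alpha_j)$ for all $j$. Two fixed phonons $\alpha_1,\alpha_2$ with different velocities determine $\gamma$ and $\beta$, and $\alpha_3$ is arbitrary. So this identity holds for every $\alpha$. Periodicity forces $\gamma=0$, and $h=\beta\Omega+c_\sigma$.

Choose $k$ with $\omega(k)=2$. Each of the following sets of six phonons has total momentum and frequency zero:

- three copies of $(0,+)$ and three of $(0,-)$;
- four copies of $(0,+)$, together with $(k,-)$ and $(-k,-)$.

Add $\alpha_1,\alpha_2$ to both sets, and complete them by the same $n-8$ phonons. Comparing the two sums of $h$ gives $c_+=c_-$, and then $c_\pm=0$. Thus $f=\beta/\omega$.

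Since $\mathcal K$ is compact and $\nu\ge c$, the operator $L$ has a spectral gap. The decay in $H^{50}$ follows from $e^{-tL}=e^{-t\nu}+\int_0^te^{-(t-r)\nu}\mathcal Ke^{-rL}dr$. ∎

So energy is the only collision invariant, and the second zero mode met in [BK1] is absent. The function $v/\omega$ is orthogonal to $1/\omega$. By cubic symmetry,
$$(v_i/\omega,\ L^{-1}(v_j/\omega))=\kappa_0\delta_{ij},\qquad 0<\kappa_0<\infty. \tag{30}$$
By the maximum principle and parabolic regularity, (4) has a smooth positive solution $T$ for all times.

**Lemma 8.** *For $R\ge R_0$, the equation*
$$\partial_tW+R\,v\cdot\nabla W=R^2\mathcal C(W),\qquad W(0)=T_{\rm in}/\omega, \tag{31}$$
*has a solution in $C([0,S];H^{50}(dX\,d\alpha))$. For a smooth function $T_1(t,X)$ independent of $R$, and uniformly in $t,X,\alpha$,*
$$W=\frac T\omega+\frac1R\Big(\frac{T_1}\omega-T^{2-n}\,\nabla T\cdot L^{-1}\frac v\omega\Big)+O\big(R^{-2}+R^{-1}e^{-cR^2t}\big). \tag{32}$$

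**Proof.** We use a truncated Hilbert expansion, as in [Ca], together with an initial layer:
$$W^{\rm a}=\sum_{j=0}^{400}R^{-j}W_j(t)+\sum_{j=1}^{400}R^{-j}V_j(R^2t).$$
Here $W_j=T_j/\omega+W_j^\perp$, with $W_j^\perp$ orthogonal to $1/\omega$, and $W_0=T/\omega$. The terms of order $R^{2-j}$ in (31) give
$$\partial_tW_{j-2}+v\cdot\nabla W_{j-1}=-T^{n-2}LW_j+Q_j,$$
where $Q_j$ depends on $W_0,\dots,W_{j-1}$ and is orthogonal to $1/\omega$. This determines $W_j^\perp$, provided that
$$2\partial_tT_{j-2}+\nabla\cdot(v/\omega,W_{j-1})=0.$$
The case $j=1$ gives the function $W_1^\perp$ shown in (32). For $j=2$ the condition is (4).

For $i\ge1$, $W_{i+1}^\perp$ equals $-T^{2-n}\nabla T_i\cdot L^{-1}(v/\omega)$ plus an affine function of $T_i$ with known coefficients. There is no term in $T_1^2$ when $i=1$, because $\mathcal C$ vanishes on all multiples of $1/\omega$. So the condition for $j=i+2$ is a linear parabolic equation for $T_i$.

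For the layer, Taylor expand the $W_i$ at $t=0$. In the variable $\rho=R^2t$ we get
$$\partial_\rho V_j+T_{\rm in}^{n-2}LV_j=Q_j'.$$
The source involves only terms of index less than $j$ and powers of $\rho$, and each of its terms contains some $V_i$. By induction it decays exponentially. We take $V_j^\perp(0)=-W_j^\perp(0)$, and integrate the kernel component from $\rho=\infty$. By Lemma 7, $V_j$ and its $X$-derivatives decay exponentially. We then choose $T_j(0)$ so that $W_j(0)+V_j(0)=0$. The resulting $W^{\rm a}$ has the right initial value, and it solves (31) up to $O(R^{-398})$ in $H^{50}$.

Consider next the linearization of (31) at $W^{\rm a}=T/\omega+O(1/R)$. The range of $D\mathcal C$ is orthogonal to $1/\omega$. By Lemma 7 and (12), a solution $f$ therefore satisfies, in $L^2(\omega^2dX\,d\alpha)$,
$$\frac d{dt}\|f\|^2\le-cR^2\|f^\perp\|^2+CR\,\|f^\perp\|\,\|f\|\le C\|f\|^2.$$
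Differentiating the equation, we see by induction that each $X$-derivative costs at most a factor $CR^2$.

For $k$-derivatives write $D\mathcal C(W^{\rm a})=-\nu^{\rm a}+\mathcal K^{\rm a}$. Here $\nu^{\rm a}=-2\operatorname{Re}d(W^{\rm a})$ is positive for large $R$, and $\mathcal K^{\rm a}$ is smoothing in $k$ by (12). The flow of $Rv\cdot\nabla+R^2\nu^{\rm a}$ is a contraction in $L^2$. Its commutators with $\partial_k$ either lower the order at a cost $R^2$, or trade a $k$-derivative for an $X$-derivative at a cost $R$. So each $k$-derivative costs at most $CR^3$. The linearized propagator is thus $O(R^{150})$ on $H^{50}$.

By (12) and Leibniz' rule, $\mathcal C$ is a bounded polynomial map on $H^{50}(dX\,d\alpha)$. Hence (31) has a local solution. While $y=\sup_t\|W-W^{\rm a}\|_{H^{50}}$ is at most one, it satisfies
$$y\le CR^{150}(R^{-398}+R^2y^2).$$
By continuity the solution exists on $[0,S]$, with $y\le CR^{-248}$. ∎

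**Proof of Theorem 1.** Let $W$ be given by Lemma 8. Then $W(t/R)$ solves (8) on $[0,RS]$, and $H^{50}\subset C^{40}$. The state (3) has covariance $\operatorname{Op}(T_{\rm in}/\omega)+O(1/N)$. So Theorem 2 applies, up to the time $RSN$. Express $q$ and $p$ through $u$, and use $\omega v_i=\sigma\sin k_i$. At time $RNt$, in the original units and uniformly as $N\to\infty$,
$$\vartheta^{-1}\mathbb E|p_x|^2=\int\omega\,W(t,x/N,\alpha)\,d\alpha+o(1),\qquad \vartheta^{-1}\mathbb Ej_x=\int\omega v\,W(t,x/N,\alpha)\,d\alpha+o(1).$$
Insert (32), and use $\int d\alpha=2$, $\int v\,d\alpha=0$ and (30). This gives (5) and (6). Local equilibrium follows in the same way, because the higher cumulants vanish as $N\to\infty$. ∎

Let us say where the assumptions were used. The dimension enters through (10): Lemma 1 needs a decay exponent larger than one. The $n$-fold symmetry turns the moments in Lemma 3 into cumulants. The size of $n$ makes these cumulants so small that they can be summed over the whole lattice. Our $n_0$ is an absolute constant, but a very large one, and we have not tried to reduce it. The argument does not cover the quartic potential, for which we expect the mean frequency shift to violate the first bound in (15). The temperature tends to zero as $N\to\infty$, and we have no useful bound on $N_0(R)$. Fourier's law at fixed temperature, and in the stationary state between two baths, remains open for (2).

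It remains to place Theorem 2 among earlier results. For a deterministic nonlinear lattice, Lukkarinen and Spohn [LS] reached short kinetic times for correlations in equilibrium. Out of equilibrium, the results for the FPUT chain [VW] stop short of the kinetic time. Inhomogeneous wave kinetic equations have been obtained below the kinetic time [ACG], with added noise [HRST], and for the Wick ordered Schrödinger equation [HSZ]. The heat equation was derived in [CLO] for a harmonic chain subject to a fast external chaotic force. The closest results in spirit are those of Deng and Hani [DH2], who reached arbitrary kinetic times for the homogeneous cubic Schrödinger equation, and of Deng, Hani and Ma [DHM], who passed from hard spheres to the fluid equations through the Boltzmann equation. We have followed their order of limits. Their proofs control diagrams of unbounded order, whereas here the order stays bounded.

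Several of our tools come from elsewhere. Approximate Gaussianity is deduced from small second derivatives in [Ch], and cumulants of a particle system are bounded through derivatives with respect to the initial data in [Du]. High traces are used to bound linearized operators in [CG] and [DH1]. Concentration estimates replace diagrams for a linear random Schrödinger equation in [BDH]. The passage from free waves to Hölder paths in Lemma 1 is a simple case of the transfer principle of [KT]. The collision invariants for four phonons were found in [Sp2].

To summarize, for the crystals (2) with $n\ge n_0$ the closure of the correlation hierarchy is exact in the kinetic limit, far from equilibrium and over any number of collision times for which the kinetic solution is smooth. This is long enough for heat to diffuse across the sample, and it does so according to Fourier's law, with the conductivity predicted by Peierls' theory.

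**References**

[AR] A. Abdesselam, V. Rivasseau, Trees, forests and jungles: a botanical garden for cluster expansions, Lecture Notes in Physics 446, Springer, 1995.

[ACG] I. Ampatzoglou, C. Collot, P. Germain, Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting, arXiv:2107.11819.

[BDH] A. Black, R. Drogin, F. Hernández, Self-consistent equations and quantum diffusion for the Anderson model, preprint, 2025.

[BLR] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in Mathematical Physics 2000, Imperial College Press.

[BK1] J. Bricmont, A. Kupiainen, Fourier's law from closure equations, Phys. Rev. Lett. 98 (2007).

[BK2] J. Bricmont, A. Kupiainen, Approach to equilibrium for the phonon Boltzmann equation, Commun. Math. Phys. 281 (2008).

[BrK] D. Brydges, T. Kennedy, Mayer expansions and the Hamilton–Jacobi equation, J. Stat. Phys. 48 (1987).

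[Ca] R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).

[CLO] G. Canestrari, C. Liverani, S. Olla, Heat equation from a deterministic dynamics, Invent. Math.

[Ch] S. Chatterjee, Fluctuations of eigenvalues and second order Poincaré inequalities, Probab. Theory Relat. Fields 143 (2009).

[CG] C. Collot, P. Germain, On the derivation of the homogeneous kinetic wave equation, arXiv:1912.10368.

[CI] J.-C. Cuenin, I. A. Ikromov, Sharp time decay estimates for the discrete Klein–Gordon equation, Nonlinearity 34 (2021); arXiv:2011.12076.

[DH1] Y. Deng, Z. Hani, On the derivation of the wave kinetic equation for NLS, arXiv:1912.09518.

[DH2] Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.

[DHM] Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

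[Du] M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, Commun. Math. Phys. 382 (2021).

[GLM] P. Germain, J. La, A. Menegaki, A review on the kinetic theory of oscillator chains, arXiv:2606.01358.

[HSZ] Z. Hani, J. Shatah, H. Zhu, Inhomogeneous turbulence for the Wick nonlinear Schrödinger equation, Comm. Pure Appl. Math. 77 (2024).

[HRST] A. Hannani, M. Rosenzweig, G. Staffilani, M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation: generalization for the inhomogeneous kinetic limit, arXiv:2210.17445.

[KT] H. Koch, D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005).

[Le] M. Ledoux, The Concentration of Measure Phenomenon, AMS, 2001.

[LS] J. Lukkarinen, H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, Invent. Math. 183 (2011).

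[Pe] R. Peierls, Zur kinetischen Theorie der Wärmeleitung in Kristallen, Ann. Phys. 395 (1929).

[Sp1] H. Spohn, The phonon Boltzmann equation, properties and link to weakly anharmonic lattice dynamics, J. Stat. Phys. 124 (2006).

[Sp2] H. Spohn, Collisional invariants for the phonon Boltzmann equation, J. Stat. Phys. 124 (2006).

[VW] K. Vassilev, B. Wu, Rigorous derivation of the wave kinetic equation for full β-FPUT system, arXiv:2605.19308.
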